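\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Wa}{\widehat{W}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dep}{dep}

\title{Lusztig's conjecture is almost true for almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lusztig's character formula is known to fail in characteristics that are
exponentially large in the Coxeter number $h$. We prove that it is
nevertheless approximately correct in a polynomial range. For every
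$\varepsilon\in(0,1)$ there are at most $(h/\varepsilon)^{O(1)}$ primes for which
the formula has relative error bigger than $\varepsilon$ on more than a
proportion $\varepsilon$ of the restricted weights. This follows from a bound
for the sum of the errors over all primes at once. We also prove that the exact
formula fails for at most $h^{O(h^2)}$ primes, and we lower Fiebig's bound for
the biggest one. The proof combines an estimate for light leaves with a random
walk on the alcoves.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lusztig's conjecture}
Let $G$ be a simple and simply connected algebraic group over $\overline{\F}_p$,
with root system $\Phi$, rank $r$ and Coxeter number $h$. By Steinberg's
theorems, the irreducible representations of $G$ and of the finite groups
$G(\F_{p^a})$ are built from the $p^r$ simple modules $L(\lambda)$ with
restricted highest weight. Lusztig \cite{Lu1} proposed a formula for the
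character of $L(\lambda)$ in terms of affine Kazhdan--Lusztig polynomials. As in
\cite{Li2}, \emph{Lusztig's conjecture} means here Kato's version \cite{Ka},
which concerns all restricted weights for $p\geq h$.

The conjecture is true when $p$ is huge, and false for some primes that are
exponential in $h$. Neither fact says whether the formula is of any use when $p$
has a reasonable size. So we ask the following.

\medskip
\textbf{Q}: \emph{How far is Lusztig's formula from the truth when $p$ is
bounded by a polynomial in $h$?}

\subsection{Earlier work on the bad primes}
Lusztig's formula gives the simple characters of the quantum group at a $p$-th
root of unity. This is due to Kazhdan--Lusztig, Lusztig and Kashiwara--Tanisaki
\cite{KL,Lu2,KT}; see also \cite{ABG}. Andersen, Jantzen and Soergel \cite{AJS}
deduced the conjecture for $p\gg0$. Fiebig \cite{Fi} found an explicit bound. It
involves factorials of ranks of Bott--Samelson objects attached to a word whose
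length has order $h^3$.

Soergel \cite{So} related a part of the conjecture to the decomposition of
Bott--Samelson bimodules. Libedinsky \cite{Li1,Li2} constructed the light leaves
and the double leaves, and used them to give an algorithm that finds the bad
primes. With closely related intersection forms, Williamson \cite{Wi} disproved
the conjecture. In the appendix to that paper, Kontorovich, McNamara and
Williamson show that the biggest bad prime for $SL_n$ grows at least
exponentially in $n$. For recent work on how widespread this torsion is, see
\cite{BT}.

Correct character formulas are now known, with $p$-Kazhdan--Lusztig polynomials
in place of the ordinary ones \cite{AMRW,RW}. We will use them. They do not by
themselves say how big the correction is.

\subsection{The main theorem}
Let $\lambda$ be a $p$-regular restricted weight, and let $\chi^{\rm Lus}(\lambda)$
be the character predicted by Lusztig. For $p>h$ the difference
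$\chi^{\rm Lus}(\lambda)-\ch L(\lambda)$ has non-negative coefficients. So the
error in the dimension is the sum of the errors in all the weight
multiplicities.

\begin{defi}
Let $0<\varepsilon<1$. A restricted weight $\lambda$ is
\emph{$\varepsilon$-accurate} if it is $p$-regular and
\[
\dim L(\lambda)\geq(1-\varepsilon)\dim\chi^{\rm Lus}(\lambda).
\]
The prime $p$ is \emph{$\varepsilon$-bad} for $\Phi$ if fewer than
$(1-\varepsilon)p^r$ restricted weights are $\varepsilon$-accurate.
\end{defi}

\begin{mainthm}\label{T1}
There is an absolute constant $C$ such that, for every irreducible root system
$\Phi$ and every $0<\varepsilon<1$,
\[
\sum_{p\ \varepsilon\text{-bad}}\log p\ \leq\ (h/\varepsilon)^{C}.
\]
\end{mainthm}

Thus the number of $\varepsilon$-bad primes is bounded by a polynomial in
$h/\varepsilon$, and none of them exceeds $\exp((h/\varepsilon)^C)$. To answer
\textbf{Q}, take $Y\geq h^{4C}$ and $\varepsilon=Y^{-1/(4C)}$. Then all the primes
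between $Y$ and $2Y$, with at most $2\sqrt{Y}$ exceptions, have the following
property: Lusztig's formula has relative error at most $\varepsilon$ outside a
proportion $\varepsilon$ of the restricted weights.

The theorem is about large rank. For the five exceptional types it follows from
\cite{AJS} by enlarging $C$, because the proportion of singular weights is at
most $|\Phi|/p$. \emph{From now on $\Phi$ has type $A$, $B$, $C$ or $D$.}

We point out two limitations. We do not exclude sporadic $\varepsilon$-bad primes
between the polynomial and the exponential bound. Also, the constant $C$ given by
the proof is large, and we have not tried to optimize it.

\subsection{Summing the errors over all primes}
Let $N$ be the number of positive roots, and consider the alcoves cut out by the
hyperplanes $\langle\xi,\alpha^\vee\rangle\in\Z$. On each restricted alcove there
are polynomials $D_p$ and $D_0$, recalled in Section \ref{dimpol}, such that
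\[
\dim L(\lambda)=p^ND_p\Big(\frac{\lambda+\rho}{p}\Big),\qquad
\dim\chi^{\rm Lus}(\lambda)=p^ND_0\Big(\frac{\lambda+\rho}{p}\Big).
\]
The polynomial $D_0$ does not depend on $p$. We can therefore fix a point $\xi$
and let $p$ vary. Define the \emph{relative error} and the \emph{depth} by
\[
\delta_p(\xi)=1-\frac{D_p(\xi)}{D_0(\xi)},\qquad
\dep(\xi)=\min_{\alpha\in\Phi}\ \mathrm{dist}(\langle\xi,\alpha^\vee\rangle,\Z).
\]

\begin{mainthm}\label{T2}
There is an absolute constant $C_1$ such that, for every point $\xi$ of every
restricted alcove, we have $0\leq\delta_p(\xi)\leq1$ for all $p\geq2h$, and
\[
\sum_{p\geq2h}\delta_p(\xi)\log p\ \leq\ \Big(\frac{h}{\dep(\xi)}\Big)^{C_1}.
\]
\end{mainthm}

No alcove is excluded here. The theorem applies in particular to the alcoves
that carry the known counterexamples.

\subsection{The exact formula}
At a rational point, a relative error that is not zero cannot be too small. This
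gives a result about Lusztig's conjecture itself.

\begin{mainthm}\label{T3}
There is an absolute constant $C_2$ such that the product of all the primes
$p\geq h$ for which Lusztig's conjecture fails is at most $\exp(h^{C_2h^2})$.
\end{mainthm}

So the conjecture fails for at most $h^{O(h^2)}$ primes, and it holds for every
$p>\exp(h^{C_2h^2})$.

\subsection{Light leaves and random walks}
Let $M$ be an integer matrix. The proportion of its rank that is lost modulo $p$,
multiplied by $\log p$ and summed over all $p$, is bounded by the logarithm of
the entries plus the logarithm of the size of $M$. Comparisons of this kind
between ranks and determinants underlie Jantzen's sum formula and Fiebig's bound.
We apply this to the intersection forms of light leaves. These matrices have
exponential size, but their entries have a polynomial number of digits.

This controls multiplicities in Bott--Samelson objects. The difficulty is to
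reach $\dim L(\lambda)$, because the usual expressions for it are alternating
sums, and these destroy relative estimates. We solve this with a random walk. It
expresses $D_p(\xi)$, up to a negligible error, as a \emph{positive} combination
of multiplicities. The words that occur have polynomial length, and the
coefficients do not depend on $p$.

Dimension polynomials are studied in \cite{BMR}, and their harmonicity and
positivity are exploited in \cite{ABM}. The way we fold a walk into a sequence of
parabolic subgroups comes from the theory of galleries \cite{GL}.

\subsection{Structure of the paper}
Section \ref{prel} fixes the notation and states the results that we quote. In
Section \ref{leaves} we bound the intersection forms. In Section \ref{bridge} we
relate them to dimension polynomials. Section \ref{walk} studies the random walk,
and Section \ref{proofs} contains the proofs of the three theorems.

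\section{Preliminaries}\label{prel}

\subsection{Alcoves}
Let $X$ be the weight lattice, $W$ the Weyl group, $w_0$ its longest element and
$f=|X/\Z\Phi|$. We have $r<h$, $f\leq h$ and $r\leq N\leq r^2$. We give
$V=X\otimes\R$ the Euclidean structure of Bourbaki's tables. Then roots and
coroots have length at most $2$, and the fundamental weights $\omega_i$ have
length at most $r$.

The affine Weyl group $\Wa=W\ltimes\Z\Phi$ acts on $V$. It is a Coxeter group,
generated by the set $\mathcal S$ of reflections in the walls of
\[
A_0=\{\xi\in V\mid 0<\langle\xi,\alpha^\vee\rangle<1\text{ for all }\alpha>0\}.
\]
We write $l$ for its length function. Every point of $A_0$ has depth at most
$1/h$. We call $x\in\Wa$ \emph{dominant} if $xA_0$ lies in the dominant chamber,
and \emph{restricted} if $xA_0$ lies in the box
$\Pi=\{\sum c_i\omega_i\mid 0<c_i\leq1\}$. In characteristic $p$ we put
\[
x\cdot\lambda=p\,x\Big(\frac{\lambda+\rho}{p}\Big)-\rho .
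\]

For $J\subsetneq\mathcal S$ the subgroup $W_J$ is finite, and its longest element
$w_J$ has length at most $N$. We put
\[
b_J=\sum_{u\in W_J}u\in\Z[\Wa].
\]

\subsection{Dimension polynomials}\label{dimpol}
Let $\chi(\mu)$ be the Weyl character. Its dimension is $\Delta(\mu+\rho)$, where
\[
\Delta(\xi)=\prod_{\alpha>0}
\frac{\langle\xi,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}.
\]
Let $\cP$ be the $\Z$-span of the polynomials $\xi\mapsto\Delta(y\xi)$, for
$y\in\Wa$.

\begin{lem}\label{harm}
Every $d\in\cP$ has the following properties.
\begin{enumerate}
\item It is harmonic and has degree at most $N$.
\item For $\xi,\nu\in V$ we have $\sum_{u\in W}d(\xi+u\nu)=|W|\,d(\xi)$.
\item If $K\geq 1$ is an integer and $K\xi\in X$, then $K^Nd(\xi)\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Up to sign, $\Delta(y\xi)$ is a translate of $\Delta$ by an element of $\Z\Phi$.
So we can assume $d=\Delta$. An anti-invariant polynomial of degree less than $N$
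is zero. Apply this to the Laplacian of $\Delta$ to get (1), and to
$\sum_u\Delta(\xi+u\nu)-|W|\Delta(\xi)$ to get (2). For (3), note that $\Delta$ is
homogeneous of degree $N$ and takes integer values on $X$.
\end{proof}

Let $p\geq 2h$. For $x$ dominant, write
$\ch L(x\cdot0)=\sum_ya^p_{y,x}\,\chi(y\cdot0)$ with $y$ dominant, and put
\[
d^p_x(\xi)=\sum_ya^p_{y,x}\,\Delta(y\xi)\in\cP .
\]
By the translation principle \cite[II.7]{Ja}, we have
$\dim L(x\cdot\lambda)=p^Nd^p_x(\xi)$ whenever $\xi=(\lambda+\rho)/p$ lies in $A_0$.
For $w$ restricted, we define $d^0_w$ in the same way from Lusztig's coefficients
\[
a^0_{y,w}=(-1)^{l(w)-l(y)}P_{w_0y,w_0w}(1).
\]
The polynomials of the introduction are given by $D_p(w\xi)=d^p_w(\xi)$ and
$D_0(w\xi)=d^0_w(\xi)$, for $\xi\in A_0$. We use two known facts.

\begin{itemize}
\item[(A)] For $p\gg0$ and $w$ restricted, $a^p_{y,w}=a^0_{y,w}$ \cite{AJS}.
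\item[(B)] For $p>h$ and $w$ restricted, $\sum_ya^0_{y,w}\chi(y\cdot0)$ is the
character of a $G$-module with highest weight $w\cdot0$. It is a reduction of the
simple quantum module; see \cite{KL,Lu2,KT,ABG} and \cite[II.H]{Ja}.
\end{itemize}
By (B), $d^0_w-d^p_w$ is a non-negative combination of the $d^p_x$ with $x$
dominant.

\subsection{Soergel bimodules}
We use the Hecke category of $\Wa$ in its presentation by generators and relations
\cite{EW}. We take a Kac--Moody realization over $\Z$ in which the simple roots,
and also the simple coroots, are part of a basis. Its Cartan matrix is the one
used in \cite{AMRW}. Let $R$ be the corresponding polynomial ring. For a word
$\underline s$ in $\mathcal S$ we have the Bott--Samelson object
$B_{\underline s}$.

Over $\F_p$ the indecomposable objects are, up to shift, the $B_z$ with $z\in\Wa$.
Their characters form the $p$-canonical basis, which depends only on the Cartan
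matrix \cite{JW}. We only need its specialization at $v=1$. This is a basis
$\{{}^pb_z\}$ of $\Z[\Wa]$. We allow $p=0$, working over $\Q$. For $b\in\Z[\Wa]$
we define integers $m^p_z(b)$ by
\[
b=\sum_zm^p_z(b)\,{}^pb_z .
\]

We call $z$ \emph{maximal} if it is the longest element of $Wz$. Then $w_0z$ is
dominant. We recall the following standard properties \cite{JW}. We have
${}^pb_{w_J}=b_J$ for all $p$. The ${}^pb_z$ with $z$ maximal form a basis of the
left $W$-invariant elements of $\Z[\Wa]$. For fixed $b$ and $p\gg0$ we have
$m^p_z(b)=m^0_z(b)$ for all $z$.

\subsection{Tilting modules}
Let $T(\mu)$ be the indecomposable tilting module with highest weight $\mu$, and
$G_1$ the Frobenius kernel. We write $b=\sum_yb(y)\,y$ for elements of $\Z[\Wa]$.
For $p\geq2h$ the following hold.

\begin{itemize}
\item[(C)] If $z$ is maximal, then
\[
\ch T(w_0z\cdot0+p\rho)=\sum_{y\in\Wa}{}^pb_z(y)\,\chi(y\cdot0+p\rho).
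\]
This is the tilting character formula of \cite{AMRW}, combined with the theorem
of \cite{RW} that the embedding of the spherical module in the antispherical
module respects the $p$-canonical bases.
\item[(D)] If $\mu$ is restricted and $\gamma$ is dominant, then
\[
T(2(p-1)\rho+w_0\mu+p\gamma)\cong T(2(p-1)\rho+w_0\mu)\otimes T(\gamma)^{(1)},
\]
and the first factor restricts to the projective cover of $L(\mu)$ over $G_1$. See
\cite{Do} and \cite[II.E.9]{Ja}.
\end{itemize}

\section{The size of light leaves}\label{leaves}

In this section we prove the following.

\begin{prop}\label{height}
Let $b=b_{J_1}\cdots b_{J_k}$, and suppose that $m=\sum_il(w_{J_i})$ is positive.
For every $z\in\Wa$ we have $0\leq m^p_z(b)\leq m^0_z(b)$ for all primes $p$, and
\[
\sum_p\big(m^0_z(b)-m^p_z(b)\big)\log p\ \leq\ 100\,m^4\,m^0_z(b).
\]
\end{prop}

\subsection{Some choices}
Light leaves depend on choices of reduced expressions and of braid moves. We need
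economical ones.

\begin{lem}\label{rex}
One can choose a reduced expression $\underline x$ of each $x\in\Wa$ with the
following property. If $xs<x$, then $\underline x$ and $(\underline{xs},s)$ are
connected by at most $l(x)^2$ braid moves.
\end{lem}

\begin{proof}
In rank one there is nothing to prove. Otherwise fix a generic point $o\in A_0$.
For a generic $q\in xA_0$, the segment $[o,q]$ crosses one hyperplane at a time,
so it gives a reduced expression of $x$.

Move $q$ along a generic segment inside $xA_0$. The expression changes only when
$[o,q]$ passes through a face of codimension two, and then it changes by one braid
move. At that moment $[o,q]$ meets the intersection of two of the $l(x)$
hyperplanes separating $A_0$ from $xA_0$. Each such intersection meets the swept
triangle at most once. So any two expressions obtained in this way are connected
by at most $l(x)^2/2$ moves.

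Let $\underline x$ be any one of them. If $xs<x$, take two points on a generic ray
from $o$, just before and just after the common face of $xsA_0$ and $xA_0$. They
give expressions $\underline t$ of $xs$ and $(\underline t,s)$ of $x$. Now apply
the previous paragraph to $xs$ and to $x$.
\end{proof}

We call \emph{elementary} a morphism $\mathrm{id}\otimes g\otimes\mathrm{id}$,
where $g$ is the dot $B_s\to R$, the trivalent vertex $B_sB_s\to B_s$, a braid
morphism, or the adjoint of one of these.

Recall how a light leaf of a word of length $m$ is built \cite{Li1,Li2,EW}. One
reads the word letter by letter. At each letter one applies braid moves, at most
one trivalent vertex, at most one dot, and braid moves again. We return to the
expressions of Lemma \ref{rex} after every letter. Then each leaf, and each
adjoint leaf, is a composition of at most
\begin{equation}\label{count}
m(2m^2+2)\leq4m^3
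\end{equation}
elementary morphisms.

\subsection{The intersection matrix}
Fix a reduced expression $\underline{w}_J$ of $w_J$. Over $\Q$, Soergel's Hom
formula shows that the morphisms between $B_{w_J}$ and $B_{\underline w_J}$, in
either direction, have graded rank $(1+v^2)^{l(w_J)}$. So in degree zero they are
unique up to a scalar, and there is exactly one degree zero idempotent $e_J$ of
$B_{\underline w_J}$ with image isomorphic to $B_{w_J}$. As the $p$-canonical
element of $w_J$ is the Kazhdan--Lusztig one, such an idempotent exists over every
$\Z_p$. Thus $e_J$ is defined over $\Z$.

Let $\underline s$ be the concatenation of the $\underline w_{J_i}$, and let
$e=e_{J_1}\otimes\cdots\otimes e_{J_k}$. In every characteristic the image of $e$
has class $b$. Given two light leaves
$L,L':B_{\underline s}\to B_{\underline z}$, the morphism $L'\circ e\circ L^a$ is,
modulo lower terms, a polynomial times the identity. Here $L^a$ is the adjoint
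leaf. Let $M(L',L)\in\Z$ be the constant term of this polynomial.

The light leaves are a basis of the morphisms to $B_{\underline z}$ modulo lower
terms. So $M$ is the matrix of the intersection form of $\mathrm{Im}(e)$ at $z$
with respect to spanning sets, with all degrees taken together. Multiplicities are
ranks of intersection forms \cite[Section 3]{JW}. Hence
\begin{equation}\label{rank}
m^p_z(b)=\mathrm{rank}_{\F_p}M,\qquad m^0_z(b)=\mathrm{rank}_{\Q}M\leq2^m .
\end{equation}

\begin{lem}\label{entries}
The entries of $M$ have absolute value at most $(10m)^{33m^3}$.
\end{lem}

\begin{proof}
We work with bimodules over $\Q$ and localize. For a subexpression $\mathbf e$ of a
word $(s_1,\dots,s_n)$, let $x_i(\mathbf e)$ be its partial products. The element
$f_0\otimes\cdots\otimes f_n$ defines the function
\[
\mathbf e\mapsto f_0\prod_{i\geq1}x_i(\mathbf e)(f_i).
\]
In this way morphisms become matrices indexed by subexpressions, with entries in
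the fraction field of $R$. The matrix of $\mathrm{id}\otimes g\otimes\mathrm{id}$
is block diagonal. Its blocks are the matrix of $g$, twisted by the partial
product to the left of $g$.

The non-zero entries of the dot, the trivalent vertex and their adjoints are $1$,
$\alpha_s$ and $\pm\alpha_s^{-1}$. The morphism $e_J$ is the push-forward from the
Bott--Samelson variety to the flag variety of type $J$, followed by the pull-back.
By the localization formula, its $(\mathbf e,\mathbf e')$ entry is zero unless
$\mathbf e$ and $\mathbf e'$ have the same product. In that case it is
\[
\pm\prod_{\beta\in\Phi_J^+}\beta\ \Big/\ \prod_ix_i(\mathbf e')(\alpha_{s_i}),
\]
where $\Phi_J^+$ is the set of positive roots of $W_J$. The braid morphisms are
given by the same formula with $|J|=2$, using the two reduced expressions of
$w_J$. In that case $l(w_J)\leq4$.

Now evaluate at a point where every simple root takes the value $1$. Each real
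root is sent to its height, which is a non-zero integer. All the roots that occur
have the form $x(\alpha_s)$ with $l(x)\leq2m$. In our affine types a simple
reflection changes the height of a real root by at most $2$. So these heights have
absolute value at most $4m+1\leq5m$.

We use the submultiplicative norm given by the biggest sum of absolute values in a
row. An elementary morphism has norm at most $2^4(5m)^4=(10m)^4$, and $e$ has norm
at most $(10m)^m$. By \eqref{count}, the norm of $L'\circ e\circ L^a$ is at most
$(10m)^{32m^3+m}$.

If this morphism has non-zero degree, then $M(L',L)=0$. Otherwise $M(L',L)$ is its
diagonal entry at the subexpression $(1,\dots,1)$ of $\underline z$, because lower
terms vanish there. This entry is a constant, so the evaluation does not change
it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
The first statement follows from \eqref{rank}. Let $n=m^0_z(b)$, which we can
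assume to be positive. Choose a non-singular $n\times n$ submatrix $M'$ of $M$. Its
rank modulo $p$ is at most $m^p_z(b)$, so $p^{\,n-m^p_z(b)}$ divides $\det M'$ for
every $p$. Therefore
\[
\sum_p\big(n-m^p_z(b)\big)\log p\leq\log|\det M'|
\leq n\log\big(2^m(10m)^{33m^3}\big)\leq100\,m^4n .\qedhere
\]
\end{proof}

\section{From Soergel bimodules to simple modules}\label{bridge}

For $d\in\cP$ and a left $W$-invariant element $b\in\Z[\Wa]$, we define
\[
\langle b,d\rangle=\frac1{|W|}\sum_{y\in\Wa}b(y)\,d(y^{-1}0).
\]
Here $y^{-1}0$ refers to the action on $V$, so this pairing does not involve $p$.

\begin{lem}\label{hom}
Let $p\geq2h$. If $z$ is maximal and $x$ is dominant, then
\[
\langle{}^pb_z,d^p_x\rangle=
\dim\Hom_{G_1}\big(T(w_0z\cdot0+p\rho),L(x\cdot0)\big).
\]
\end{lem}

\begin{proof}
We use $G_1T$-modules and their translation functors \cite[II.9]{Ja}. Let
$\widehat Z(\mu)$ be the baby Verma module, $\Theta_s$ the wall-crossing functor,
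and $L=L(x\cdot0)$. For a word $(s_1,\dots,s_n)$ put
\[
b=\Big(\sum_{u\in W}u\Big)(1+s_1)\cdots(1+s_n),\qquad
P=\Theta_{s_n}\cdots\Theta_{s_1}T_{-\rho}^0\widehat Z(-\rho).
\]
Then $P$ is projective, with character $\sum_yb(y)\ch\widehat Z(y\cdot0)$.

The space $\Hom_{G_1}(P,L)$ is the sum of the $\Hom_{G_1T}(P\otimes p\nu,L)$ over
$\nu\in X$. Only $\nu\in\Z\Phi$ can contribute, because $p\nmid f$. The block of
$-\rho$ is semisimple. Its simple objects are the $\widehat Z(-\rho+p\nu)$ with
$\nu\in\Z\Phi$, and they have dimension $p^N$. By adjunction,
\[
\dim\Hom_{G_1}(P,L)=p^{-N}\dim T_0^{-\rho}\Theta_{s_1}\cdots\Theta_{s_n}L .
\]
On characters, $\Theta_s$ sends $\chi(y\cdot0)$ to $\chi(y\cdot0)+\chi(ys\cdot0)$.
The functor $T_0^{-\rho}$ sends it to $\chi(y\cdot(-\rho))$, which has dimension
$p^N\Delta(y0)$. So the right-hand side is
\[
\sum_{\mathbf e\in\{0,1\}^n}d^p_x(s_n^{e_n}\cdots s_1^{e_1}0)
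=\langle b,d^p_x\rangle .
\]

These elements $b$ span the left $W$-invariants of $\Z[\Wa]$. A projective
$G_1T$-module is determined by its character. So
$\dim\Hom_{G_1}(P,L)=\langle b,d_x^p\rangle$ for every left $W$-invariant $b$ and
every projective $P$ with character $\sum_yb(y)\ch\widehat Z(y\cdot0)$. By (C),
(D) and Brauer's formula, this applies to $b={}^pb_z$ and
$P=T(w_0z\cdot0+p\rho)\otimes(-p\rho)$.
\end{proof}

Fix a restricted $w$. Let $\Gamma$ be the set of dominant weights $\gamma$ with
$\gamma+\rho\in\Z\Phi$. For $\gamma\in\Gamma$ we put
\[
z_\gamma=w_0\,t_{\gamma+\rho}\,w_0w\in\Wa,
\]
where $t_\nu$ is the translation by $\nu$. These elements are maximal and do not
depend on $p$.

\begin{prop}\label{pair}
Let $b=b_{J_1}\cdots b_{J_k}$ with $W_{J_1}=W$, and let $p\geq2h$. Then
$\langle b,d^p_x\rangle\geq0$ for every dominant $x$. Moreover
\[
\langle b,d^p_w\rangle\geq
\sum_{\gamma\in\Gamma}m^p_{z_\gamma}(b)\,\Delta(\gamma+\rho),
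\qquad
\langle b,d^0_w\rangle=
\sum_{\gamma\in\Gamma}m^0_{z_\gamma}(b)\,\Delta(\gamma+\rho).
\]
\end{prop}

\begin{proof}
The element $b$ is a non-negative combination of the ${}^pb_z$ with $z$ maximal.
So the first statement follows from Lemma \ref{hom}.

For $z$ maximal, write $w_0z\cdot0+p\rho=2(p-1)\rho+w_0\mu+p\gamma$, with $\mu$
restricted and $\gamma$ dominant. The equality $\mu=w\cdot0$ means that
\[
w_0z\cdot0=w_0w\cdot0+p(\gamma+\rho).
\]
As $p\nmid f$, this holds exactly when $\gamma\in\Gamma$ and $z=z_\gamma$. By (D)
and Lemma \ref{hom},
\[
\langle b,d^p_w\rangle=\sum_{\gamma\in\Gamma}m^p_{z_\gamma}(b)\dim T(\gamma).
\]
The inequality follows from $\dim T(\gamma)\geq\Delta(\gamma+\rho)$.

Now keep $b$ fixed and take $p\gg0$. Then $d^p_w=d^0_w$ by (A), the multiplicities
are those of characteristic zero, and the finitely many $T(\gamma)$ that occur are
Weyl modules. This gives the equality.
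\end{proof}

\section{A random walk}\label{walk}

Let $\Omega$ be the set of weights of the natural representation in types $A$,
$C$ and $D$, and of the spin representation in type $B$. It is a single $W$-orbit.
For every root $\alpha$ the numbers $\langle\nu,\alpha^\vee\rangle$, with
$\nu\in\Omega$, lie in $\{0,\pm1\}$. By inspection, at least a proportion $1/h$ of
them are equal to $1$.

Fix an integer $K\geq2$, a point $\xi\in A_0$ with $K\xi\in\Z\Phi$, and a multiple
$k\geq N$ of $f$. Let $\nu_1,\dots,\nu_k$ be independent and uniformly distributed
in $\Omega$. We put
\[
\xi_i=\xi+(\nu_1+\cdots+\nu_i)/K .
\]
Note that $K\xi_k\in\Z\Phi$. For $d\in\cP$ we define
\[
\Lambda_k(d)=K^r\ \E\big[\,d(\xi_k)\,\mathbf 1_{\{\xi_k\in\Z\Phi\}}\,\big].
\]
We will compute $\Lambda_k$ in two ways.

\subsection{Folding the walk}

\begin{lem}\label{fold}
There are finitely many elements $b$ and real numbers $c_b\geq0$ such that
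\[
\Lambda_k(d)=\sum_bc_b\,\langle b,d\rangle\qquad\text{for all }d\in\cP .
\]
Each $b$ is a product of $k+1$ elements $b_J$, the first of which has $W_J=W$.
\end{lem}

\begin{proof}
Let $\zeta_i$ be the point of $\overline{A_0}$ in the $\Wa$-orbit of $\xi_i$, and let
$W_{J_i}$ be its stabilizer. The points $\xi_i$ and $\xi_{i+1}$ lie in $K^{-1}X$,
and each coroot changes by at most $1/K$ between them. So no reflecting hyperplane
strictly separates them, and they lie in a common closed alcove. Thus, if
$\xi_i=x\zeta_i$, then $\xi_{i+1}\in xW_{J_i}\zeta_{i+1}$.

The transition probabilities of the walk are invariant under $\Wa$. This has two
consequences. First, given $\xi_i$ and $\zeta_{i+1}$, the point $\xi_{i+1}$ is
uniformly distributed in $xW_{J_i}\zeta_{i+1}$. Second, the law of
$(\zeta_{i+1},\dots,\zeta_k)$ given $\xi_0,\dots,\xi_i$ depends only on $\zeta_i$.

By induction, given the sequence $(\zeta_0,\dots,\zeta_k)$, the point $\xi_k$ has
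the law of
\[
u_0u_1\cdots u_{k-1}\zeta_k,
\]
with the $u_i\in W_{J_i}$ independent and uniform. Now $\xi_k\in\Z\Phi$ if and only
if $\zeta_k=0$, and then $W_{J_k}=W$. In this case the conditional expectation of
$d(\xi_k)$ is
\[
\langle b_{J_k}b_{J_{k-1}}\cdots b_{J_0},\,d\rangle\ \Big/\ \prod_{i<k}|W_{J_i}| .
\]
We conclude by summing over the sequences with $\zeta_k=0$.
\end{proof}

\subsection{Mixing}
Let $\|d\|$ be the maximum of $|d(\xi+\sigma/K)|$, where $\sigma$ runs over the sums
of at most $N$ elements of $\Omega$.

\begin{lem}\label{mix}
For every $d\in\cP$,
\[
|\Lambda_k(d)-d(\xi)|\ \leq\ K^r(2k+2)^N
\exp\Big(-\frac{8(k-N)}{hK^2}\Big)\,\|d\| .
\]
\end{lem}

\begin{proof}
Extend each of the $K^r$ characters $\tau$ of $\Z\Phi/K\Z\Phi$ to a unitary
character of $X$, the trivial one trivially. Then
\[
\Lambda_k(d)=\sum_\tau\tau(K\xi)\
\E\big[\tau(\nu_1)\cdots\tau(\nu_k)\,d(\xi_k)\big].
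\]
By Lemma \ref{harm}(2), the trivial character contributes exactly $d(\xi)$.

Let $\tau$ be non-trivial. There is a root $\alpha$ such that $\tau(\alpha)$ is a
$K$-th root of unity different from $1$. Pair each $\nu\in\Omega$ satisfying
$\langle\nu,\alpha^\vee\rangle=1$ with $\nu-\alpha$. We have
$|\tau(\nu)+\tau(\nu-\alpha)|\leq2\cos(\pi/K)$. Since $1-\cos(\pi/K)\geq4/K^2$, we
obtain
\[
|\E[\tau(\nu_i)]|\leq1-\frac{8}{hK^2}\leq\exp\Big(-\frac8{hK^2}\Big).
\]

Let $\nabla_i$ be the difference operator
$g\mapsto g(\,\cdot+\nu_i/K)-g$. As $d$ has degree at most $N$,
\[
d(\xi_k)=\sum_{I\subseteq\{1,\dots,k\},\ |I|\leq N}
\Big(\prod_{i\in I}\nabla_i\Big)d\,(\xi).
\]
There are at most $(k+1)^N$ terms. The term indexed by $I$ is bounded by
$2^N\|d\|$, and it is independent of the $\nu_i$ with $i\notin I$. Each of these at
least $k-N$ indices contributes a factor $\E[\tau(\nu_i)]$ to the expectation. The
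lemma follows.
\end{proof}

\begin{cor}\label{pos}
Let $p\geq2h$ and let $w$ be restricted. On $A_0$ we have
\[
0\leq d^p_w\leq d^0_w\leq1\qquad\text{and}\qquad d^0_w>0 .
\]
\end{cor}

\begin{proof}
Let $x$ be dominant. By Lemma \ref{fold} and Proposition \ref{pair} we have
$\Lambda_k(d^p_x)\geq0$. Letting $k\to\infty$ in Lemma \ref{mix}, we get
$d^p_x(\xi)\geq0$. As $K$ varies, the admissible points $\xi$ are dense, so
$d^p_x\geq0$ on $A_0$. With (B), this gives $0\leq d^p_w\leq d^0_w$.

Restricted simple modules have dimension at most $p^N$. Using (A) and letting
$p\to\infty$, we get $d^0_w\leq1$. Finally, $d^0_w$ is harmonic, non-negative and not
identically zero, so it is positive on the open set $A_0$.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

Corollary \ref{pos} shows that $0\leq\delta_p\leq1$ on every restricted alcove.

\subsection{Rational points}

\begin{prop}\label{rat}
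Let $w$ be restricted and $K$ a positive integer. Let $\xi\in A_0$ satisfy
$K\xi\in\Z\Phi$ and $\dep(\xi)>N/K$. Then
\[
\sum_{p\geq2h}\delta_p(w\xi)\log p\leq300\,K^{24}.
\]
\end{prop}

\begin{proof}
As $\dep(\xi)\leq1/h$, we have $K>Nh$. We run the walk for $k=fK^4$ steps, so that
$k+1\leq K^5$. Put $g_p=d^0_w-d^p_w$.

The points that define $\|\cdot\|$ lie in $A_0$, because $\dep(\xi)>N/K$. So
$\|d^0_w\|\leq1$ and $\|g_p\|\leq1$, by Corollary \ref{pos}. We also have
$8(k-N)/(hK^2)\geq4K^2/h\geq4NK$. For $d=d^0_w$ and for $d=g_p$, Lemma \ref{mix}
gives
\[
|\Lambda_k(d)-d(\xi)|\leq K^{7N}e^{-4NK}\leq\tfrac12K^{-N}.
\]
By Lemma \ref{harm}(3), the non-negative numbers $d^0_w(\xi)$ and $g_p(\xi)$ lie in
$K^{-N}\Z$, and the first one is not zero. Therefore
\begin{equation}\label{compare}
\Lambda_k(d^0_w)\leq\tfrac32\,d^0_w(\xi),\qquad\text{and}\qquad
g_p(\xi)\leq2\Lambda_k(g_p)\ \text{ if }g_p(\xi)\neq0 .
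\end{equation}

Take the elements $b$ and the numbers $c_b$ of Lemma \ref{fold}. They do not depend
on $p$. Define
\[
U_p=\sum_bc_b\sum_{\gamma\in\Gamma}
\big(m^0_{z_\gamma}(b)-m^p_{z_\gamma}(b)\big)\Delta(\gamma+\rho)\ \geq0 .
\]
Proposition \ref{pair} gives $\Lambda_k(g_p)\leq U_p$. By \eqref{compare}, we have
$g_p(\xi)\leq2U_p$ for every $p\geq2h$.

Each $b$ has total length $m\leq(k+1)N\leq K^6$. Propositions \ref{height} and
\ref{pair} now give
\[
\sum_pU_p\log p\ \leq\ 100K^{24}\sum_bc_b\sum_{\gamma\in\Gamma}
m^0_{z_\gamma}(b)\,\Delta(\gamma+\rho)\ =\ 100K^{24}\Lambda_k(d^0_w).
\]
Using \eqref{compare} again, we obtain
$\sum_{p\geq2h}g_p(\xi)\log p\leq300K^{24}d^0_w(\xi)$. This is the claim, since
$\delta_p(w\xi)=g_p(\xi)/d^0_w(\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
The relative error varies slowly inside an alcove.

\begin{lem}\label{harnack}
Let $\xi$ be a point of a restricted alcove with $\dep(\xi)\geq\eta>0$, and suppose
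that $|\xi-\xi'|\leq\eta/(8r)$. Then $\xi'$ lies in the same alcove,
$\dep(\xi')\geq\eta/2$, and
\[
\delta_p(\xi)\leq2\,\delta_p(\xi')\qquad\text{for all }p\geq2h .
\]
\end{lem}

\begin{proof}
Coroots have length at most $2$. This gives the first two statements, and shows
that the open ball of radius $\eta/2$ around $\xi$ lies in the alcove. Put
$t=1/(4r)$. By Harnack's inequality, a non-negative harmonic function $g$ on this
ball satisfies
\[
\tfrac34\,g(\xi)\leq\frac{1-t}{(1+t)^{r-1}}\,g(\xi)\leq g(\xi')
\leq\frac{1+t}{(1-t)^{r-1}}\,g(\xi)\leq\tfrac43\,g(\xi).
\]
We apply this to $D_0-D_p$ and to $D_0$, and use $16/9\leq2$.
\end{proof}

Let $\xi\in wA_0$ with $w$ restricted. Put $\eta=\dep(\xi)$ and
$K=\lceil8r^2/\eta\rceil$. Round the coordinates of $\xi$, in the basis of simple
roots, to multiples of $1/K$. We obtain a point $\xi'$ with $K\xi'\in\Z\Phi$ and
\[
|\xi-\xi'|\leq r/K\leq\eta/(8r).
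\]
By Lemma \ref{harnack} we have $\dep(\xi')\geq\eta/2>N/K$. The depth and the lattice
$K^{-1}\Z\Phi$ are invariant under $\Wa$, so Proposition \ref{rat} applies to
$w^{-1}\xi'$. We conclude that
\[
\sum_{p\geq2h}\delta_p(\xi)\log p\leq600\,K^{24}.
\]
Since $r<h$ and $h/\eta\geq4$, this is at most $(h/\eta)^{C_1}$ for an absolute
constant $C_1$. \qed

\subsection{Proof of Theorem \ref{T1}}
Put $\eta=\varepsilon/(6N)$ and $p_0=8r^3/\eta$. Note that $p_0\geq2h$. Normalize the
Lebesgue measure so that $\Pi$ has volume one, and define
\[
I_p=\int_{\{\xi\in\Pi\,\mid\,\dep(\xi)\geq\eta/2\}}\delta_p(\xi)\,d\xi .
\]
By Theorem \ref{T2},
\begin{equation}\label{int}
\sum_{p\geq2h}I_p\log p\leq(2h/\eta)^{C_1}.
\end{equation}

Let $p\geq p_0$. For a restricted weight $\lambda$ put $\xi_\lambda=(\lambda+\rho)/p$.
We call $\lambda$ \emph{deep} if $\dep(\xi_\lambda)\geq\eta$. Deep weights are
$p$-regular. For each root $\alpha$, the residue of
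$\langle\lambda+\rho,\alpha^\vee\rangle$ modulo $p$ is uniformly distributed as
$\lambda$ runs over the restricted weights. So the proportion of restricted weights
that are not deep is at most
\[
N(2\eta+1/p)\leq3N\eta=\varepsilon/2 .
\]

The cells $\xi_\lambda-\{\sum c_i\omega_i\mid0\leq c_i<1/p\}$ partition $\Pi$. Each
has volume $p^{-r}$ and diameter at most $r^2/p\leq\eta/(8r)$. Integrating the
inequality of Lemma \ref{harnack} over the cells of the deep weights, we get
\[
p^{-r}\sum_{\lambda\text{ deep}}\delta_p(\xi_\lambda)\leq2I_p .
\]

Suppose that $p$ is $\varepsilon$-bad. Then at least $\varepsilon p^r/2$ deep weights
are not $\varepsilon$-accurate, which means that $\delta_p(\xi_\lambda)>\varepsilon$.
Hence $I_p\geq\varepsilon^2/4$. With \eqref{int}, this gives
\[
\sum_{p\ \varepsilon\text{-bad}}\log p\ \leq\
p_0\log p_0+4\varepsilon^{-2}(2h/\eta)^{C_1}.
\]
The right-hand side is at most $(h/\varepsilon)^C$ for an absolute constant $C$. \qed

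\subsection{Proof of Theorem \ref{T3}}
Take $\xi=\rho/h$ and $K=2h(N+1)$. Then $K\xi\in\Z\Phi$ and $\dep(\xi)=1/h>N/K$.

Suppose that Lusztig's conjecture fails for a prime $p\geq2h$. By the translation
principle it fails for $L(w\cdot0)$, for some restricted $w$. By (B), the polynomial
$d^0_w-d^p_w$ is then positive at $\rho/p$. It is harmonic and non-negative on $A_0$,
so it is positive at $\xi$ as well. By Lemma \ref{harm}(3) and Corollary \ref{pos},
\[
\delta_p(w\xi)\geq K^{-N}.
\]

There are at most $|W|$ restricted elements. By Proposition \ref{rat}, the sum of
$\log p$ over all the primes $p\geq h$ for which the conjecture fails is at most
\[
2h\log(2h)+300\,|W|\,K^{N+24}.
\]
This is at most $h^{C_2h^2}$ for an absolute constant $C_2$. \qed

\end{document}
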